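\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.3in]{geometry}
\usepackage{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Dom}{Dom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{Fast expansion into harmonics on rational polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Dirichlet Laplacian on a polygon whose angles are rational multiples of $\pi$ has a fast Fourier transform, although its eigenfunctions are in general not known in closed form. A deterministic algorithm finds the first $n$ eigenvalues to accuracy $\varepsilon$ in $n\polylog(n/\varepsilon)$ operations. After this, an expansion in the first $n$ eigenfunctions can be evaluated at $V$ arbitrary points, with $\ell^1$--$\ell^\infty$ error $\varepsilon$, in $(n+V)\polylog(n/\varepsilon)$ operations, and the adjoint has the same cost. These bounds also hold for Neumann conditions and for flat surfaces of any genus with finite holonomy. For a polygon with arbitrary angles, the algorithm finds the first $n$ eigenvalues in subquadratic time.
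\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset[-1,1]^2$ be a polygon. Its \emph{harmonics} are the orthonormal solutions $\psi_1,\psi_2,\ldots$ of
\begin{equation}\label{eq:eig}
-\Delta\psi_i=\lambda_i^2\psi_i \ \text{ in }\Omega,\qquad \psi_i=0\ \text{ on }\partial\Omega,
\end{equation}
ordered by their frequencies $0<\lambda_1\le\lambda_2\le\cdots$. We study two tasks. The first is to compute $\lambda_1,\ldots,\lambda_n$. The second is to pass between the coefficients of an expansion in $\psi_1,\ldots,\psi_n$ and its values at given points.

On a rectangle, sphere, disk or ball, both tasks take nearly linear time. In each of these cases the variables separate, and the fast algorithm starts from a formula for the harmonics. No such formula is available even for the L-shaped union of three squares.

We prove that both tasks take nearly linear time on every \emph{rational} polygon, meaning that the angle between any two sides is a rational multiple of $\pi$. This class contains the L-shaped membrane, the regular polygons, the isospectral drums of \cite{GWW}, and all polygons made of pixels. Every planar domain is exhausted by such polygons.

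The reason is dynamical. A billiard trajectory in a rational polygon takes only finitely many directions, so its direction modulo a finite group is conserved. Waves violate this conservation law, because corners diffract. However, at distance $s$ from the corners, a wave of frequency $k$ can be localized in direction to within about $1/(ks)$. Consequently, each dyadic neighborhood of a corner couples only a few degrees of freedom across any given direction. The part of \eqref{eq:eig} with $\lambda_i\approx k$ is therefore essentially a \emph{one-dimensional} problem in the direction variable, and it can be solved by divide and conquer.

\subsection{Directly related works}
Fast transforms on separable geometries include \cite{DH,RT} for the sphere, \cite{MMS} for the disk and \cite{KMMS} for the ball. For general surfaces, the closest work is the butterfly transform of Beckman, Potter and O'Neil \cite{BPO}. Its cost is analyzed on the flat torus, where the ranks of the compressed blocks grow with the frequency, so that the cost is not nearly linear. It also takes the $nV$ values of the eigenfunctions as input.

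The numerical solution of \eqref{eq:eig} on polygons has a long history; see \cite{FHM,BT}. At high frequency, the standard fast methods are those of Vergini and Saraceno \cite{VS} and Barnett and Hassell \cite{BH}, which are designed for star-shaped domains. They approximate all frequencies in a window of length $\mathcal O(1)$ near $k$ by solving a dense problem of size about $k$. This takes $\mathcal O(k^3)$ operations per window and $\mathcal O(n^2)$ in total. Merely forming one such matrix per window takes order $n^{3/2}$ operations. Our cost per window is $k\polylog(k/\varepsilon)$. We know of no earlier nearly linear algorithm for either task on a non-separable domain such as the L-shape.

Our construction uses several existing ideas. The conservation law for rational billiards is classical \cite{ZK,RB}, and its consequences for eigenfunctions are studied in \cite{BS,MR}. Windowed plane waves are used as trial functions in \cite{MB}, and \cite{CDI} keeps only wave packets near the energy shell. Explicit corner functions appear in \cite{FGW}. We avoid spurious eigenvalues by the harmonic Ritz method \cite{Mor}. Our matrix eigensolver combines nested dissection \cite{Geo} with the method of Cuppen \cite{Cup} and Gu and Eisenstat \cite{GE}; see \cite{VXCB,OX} for rank-structured versions and \cite{Sob} for a rigorous complexity analysis in the tridiagonal case. The new step is the reduction of \eqref{eq:eig} to matrices with separators of polylogarithmic size, in Lemmas~\ref{lem:approx} and~\ref{lem:width}.

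\subsection{Connection to the work on the ball}
Kileel, Marshall, Mickelin and Singer \cite{KMMS} recover the coefficients at frequency $k$ from the Fourier transform on the sphere $|\xi|=k$. They close by asking about other domains. We follow their plan of working near one shell $|\xi|=k$ at a time and reaching physical space by the nonuniform fast Fourier transform (NUFFT). Three things change on a polygon.
\begin{itemize}
\item The harmonics are singular at the corners, so one global Fourier transform is replaced by local ones on a dyadic family of disks.
\item No explicit angular basis plays the role of the spherical harmonics. We have to compute one in each window, in a compressed form that can be applied quickly.
\item The frequencies are unknown, and may be multiple or extremely close. We have to find all of them without assuming any spectral gap.
\end{itemize}

\subsection{Conventions}
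The polygon is fixed, and $C,c$ denote positive constants that depend only on it. The notation $\tO$ hides such a constant and a fixed power of $\log(n/\varepsilon)$. We count operations in exact arithmetic, with comparisons and elementary functions at unit cost. Unmarked norms are $L^2$, $\ell^2$ or operator norms. Appendix~\ref{app:conv} states the standard facts that we use.

\section{Main result}

\subsection{Setup}
A polygon is a bounded connected open set whose boundary consists of finitely many disjoint simple closed polygonal curves. Let $H=-\Delta$ be its Dirichlet Laplacian, with $\Dom H=\{u\in H^1_0(\Omega):\Delta u\in L^2(\Omega)\}$.

We measure angles from one fixed side, and let $\pi\vartheta_e$ be the angle of the side $e$. The \emph{angle rank} $D$ is defined by letting $D+1$ be the dimension of the span over $\mathbb Q$ of $1$ and the numbers $\vartheta_e$. Thus $\Omega$ is rational exactly when $D=0$. Every triangle has $D\le2$.

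\subsection{Polygon harmonics transforms}
A computation of finite accuracy cannot be expected to separate eigenfunctions whose frequencies are arbitrarily close. We call $\phi_1,\ldots,\phi_n$ an \emph{$\varepsilon$-resolved eigenbasis} if these functions are orthonormal and
\[
\phi_i\in\operatorname{span}\{\psi_j:|\lambda_j-\lambda_i|\le\varepsilon\},\qquad i=1,\ldots,n.
\]
If all frequencies different from $\lambda_i$ are more than $\varepsilon$ away from it, then $\phi_i$ is an exact eigenfunction with frequency $\lambda_i$, whatever its multiplicity.

Given points $x_1,\ldots,x_V\in\Omega$, define $B:\mathbb C^n\to\mathbb C^V$ and its adjoint by
\begin{equation}\label{eq:B}
(B\alpha)_j=\sum_{i=1}^n\alpha_i\phi_i(x_j),\qquad (B^*f)_i=\sum_{j=1}^Vf_j\overline{\phi_i(x_j)}.
\end{equation}
These are the operators studied in \cite{KMMS}, except that we leave quadrature weights to be absorbed into $f$.

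\subsection{Main analytic result}
\begin{theorem*}[Informal statement]
On a rational polygon, the first $n$ frequencies can be computed in $\tO(n)$ operations, and $B$ and $B^*$ can be applied in $\tO(n+V)$ operations. Both bounds include all precomputation.
\end{theorem*}

Theorem~\ref{thm:main} is the precise version, and it also covers irrational polygons.

\section{Algorithms}

\begin{theorem}\label{thm:main}
Let $\Omega$ be a polygon of angle rank $D$, let $n\ge2$ and $0<\varepsilon<1/2$, and put $W=n^{D/(2D+2)}$. There is an $\varepsilon$-resolved eigenbasis $\phi_1,\ldots,\phi_n$ for which the following holds.
\begin{enumerate}
\item[(a)] Algorithm~\ref{alg:pre} takes $\tO(nW^2)$ operations and returns numbers $\widetilde\lambda_i$ with $|\widetilde\lambda_i-\lambda_i|\le\varepsilon$ for $i=1,\ldots,n$.
\item[(b)] Given its output and any $x_1,\ldots,x_V\in\Omega$, Algorithms~\ref{alg:B} and~\ref{alg:Bstar} take $\tO(nW+V)$ operations. For all $\alpha$ and $f$, their outputs satisfy
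\[
\|\widetilde B\alpha-B\alpha\|_{\ell^\infty}\le\varepsilon\|\alpha\|_{\ell^1},\qquad
\|\widetilde B^*f-B^*f\|_{\ell^\infty}\le\varepsilon\|f\|_{\ell^1}.
\]
\end{enumerate}
In particular, for a rational polygon the costs are $\tO(n)$ and $\tO(n+V)$.
\end{theorem}

The method also applies to surfaces. Let $X$ be a compact connected surface triangulated by Euclidean triangles, with a Dirichlet or Neumann condition on each boundary side. Let $H$ be the operator of the form $\int_X|\nabla u|^2$ on the $H^1$ functions that vanish on the Dirichlet sides.

Place each triangle somewhere in the plane. Every interior side then determines an isometry, which moves one of its two triangles into position beside the other. Every boundary side determines a reflection. We call $X$ \emph{rational} if, for some placement, the linear parts of these maps generate a finite group. Examples are the surfaces of the five Platonic solids, all translation surfaces, and all surfaces glued from unit squares or from unit equilateral triangles.

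\begin{theorem}\label{thm:surface}
On every rational surface, the conclusions of Theorem~\ref{thm:main} hold with $W=1$.
\end{theorem}

Both theorems are proved in Appendix~\ref{app:proof}.

\begin{remark}[Optimality]
For $D=0$, the costs match the size of the input and output up to logarithmic factors. For every $D$, the exponent of $n$ is below $2$ in (a) and below $3/2$ in (b).
\end{remark}

\begin{remark}[Long times]
The function $\sum_i e^{\imath t\widetilde\lambda_i}\alpha_i\phi_i$ differs from $e^{\imath t\sqrt H}\sum_i\alpha_i\phi_i$ by at most $2|t|\varepsilon\|\alpha\|_{\ell^1}$ in $L^2$. Hence a wave with given coefficients can be evaluated at time $t$ at a cost that grows only polylogarithmically in $|t|$.
\end{remark}

\begin{remark}[Volumes]
The harmonics of the prism $\Omega\times(0,1)$ are $\psi_i(x)\sqrt2\sin(\pi mz)$. For bandlimit $\mathcal O(N)$ on an $N\times N\times N$ grid, the transform consists of $\mathcal O(N)$ planar transforms and $N^2$ sine transforms. For rational $\Omega$, it takes $N^3\polylog(N/\varepsilon)$ operations.
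\end{remark}

\subsection{Key analytic estimates}
Fix a bandlimit $\lambda\ge\max(\lambda_n,10)$ with $\lambda\le C\sqrt n$, which is possible by \eqref{eq:weyl}. We absorb constant factors into powers $\lambda^C$. Let $\eta$ be the radial cutoff of \S\ref{app:gevrey}, which equals $1$ for $|x|\le1$ and $0$ for $|x|\ge2$. That section also defines \emph{$(A,s)$-regular} functions: they have size at most $A$ and Gevrey regularity at length scale $s$.

The first estimate says that a localized solution of the Helmholtz equation has its Fourier transform near a circle.

\begin{lemma}\label{lem:shell}
Let $0<s\le1\le\mu$. Suppose that $\Delta u+\mu^2u=0$ and $|u|\le1$ on the disk $|x-z|<4s$. Let $\chi$ be $(C,s)$-regular and supported in $|x-z|\le2s$. Then
\[
|\widehat{\chi u}(\xi)|\le C\mu^2s^2\exp\Big(-c\sqrt{s\,\big||\xi|-\mu\big|}\Big).
\]
\end{lemma}

\begin{proof}
Extend $u$ by zero, and put
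\[
\kappa(y)=\frac1m\,\eta(y/s)J_0(\mu|y|),\qquad m=\int\eta(y/s)J_0(\mu|y|)^2\,\dd y\ge c\,s^2/\mu^2 .
\]
The mean of $u$ over a circle of radius $r$ about $x$ is $J_0(\mu r)u(x)$, provided the circle lies in the disk. Hence $\kappa*u=u$ on the support of $\chi$, and
\[
\widehat{\chi u}=(2\pi)^{-2}\,\widehat\chi*(\widehat\kappa\,\widehat u).
\]
The function $J_0(\mu|y|)$ is the average of $e^{\imath\omega\cdot y}$ over $|\omega|=\mu$. By \eqref{eq:decay},
\[
|\widehat\kappa(\xi)|\le C\mu^2e^{-c\sqrt{s||\xi|-\mu|}},\qquad |\widehat\chi(\xi)|\le Cs^2e^{-c\sqrt{s|\xi|}}.
\]
Also $|\widehat u|\le Cs^2$. Insert these bounds into the convolution and use
$\sqrt{||\xi|-\mu|}\le\sqrt{|\xi-\xi'|}+\sqrt{||\xi'|-\mu|}$.
\end{proof}

The second estimate concerns the corners. At a vertex $v$ with interior angle $\pi/\nu$, so that $\nu>1/2$, use polar coordinates $(r,\theta)$ with $0<\theta<\pi/\nu$. Fix $r_*\le1/8$ so small that the disks of radius $10r_*$ about the vertices are disjoint and meet $\Omega$ in sectors. Define
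\begin{equation}\label{eq:corner}
f_v=\eta\big(\lambda(x-v)/r_*\big)\,r^\nu\sin\nu\theta .
\end{equation}
This function is harmonic near $v$, so it lies in $\Dom H$. Let $\beta>0$ be the minimum of $1$ and the numbers $2\nu-1$ over all vertices.

\begin{lemma}\label{lem:corner}
Let $\psi$ be a normalized eigenfunction with frequency $\mu\le2\lambda$. There are numbers $|b_v|\le\lambda^C$ such that $\psi'=\psi-\sum_vb_vf_v$ satisfies, near each vertex,
\[
|\psi'|+r|\nabla\psi'|\le\lambda^Cr^{1+\beta}\qquad\text{for } r\le r_*/\lambda .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:sup}, $\|\psi\|_\infty\le\lambda^C$. Put $r_0=4r_*/\lambda$, so that $\mu r_0\le1$. Separation of variables gives
\[
\psi=\sum_{m\ge1}p_m\Big(\frac r{r_0}\Big)^{m\nu}\frac{\mathcal J_{m\nu}(\mu r)}{\mathcal J_{m\nu}(\mu r_0)}\sin m\nu\theta\qquad(r\le r_0).
\]
Here $\mathcal J$ is the normalized Bessel function in \eqref{eq:bessel}. The $p_m$ are the sine coefficients of $\psi$ on the arc $r=r_0$, so $|p_m|\le2\|\psi\|_\infty$.

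Take $b_v=p_1r_0^{-\nu}/\mathcal J_\nu(\mu r_0)$. For $r\le r_0/4$, the remainder of the first term is at most $\lambda^Cr^{\nu+2}$, and the other terms sum to at most $\lambda^Cr^{2\nu}$. By \eqref{eq:bessel}, the same bounds hold after applying $r\nabla$.
\end{proof}

\subsection{Choice of trial functions}\label{sec:trial}
Let $d(x)$ be the distance from $x$ to the set of vertices. There is $c_0\in(0,1/2)$ such that, for every $z\in\overline\Omega$, the disk of radius $c_0d(z)$ about $z$ meets at most one side. If it meets one, then $\Omega$ agrees with a half-plane in this disk.

Cover $\overline\Omega$, minus the vertices, by disks $D_a$ with centers $z_a\in\overline\Omega$ and radii $s_a=c_0d(z_a)/100$. We use $\mathcal O(1)$ centers in each shell $2^{-j-1}<d\le2^{-j}$; near a vertex, the shells are dilates of one another. Write $tD_a$ for the concentric disk of radius $ts_a$. Each point lies in $\mathcal O(1)$ of the disks $4D_a$. If $4D_a$ meets $4D_b$, then $s_a/2\le s_b\le2s_a$, and together these two disks meet at most one side.

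If $4D_a$ meets a side, let $\sigma_a$ be the reflection in that side. For smooth $F$ supported in $4D_a$, put
\[
\mathcal F_aF=(F-F\circ\sigma_a)|_\Omega .
\]
If $4D_a$ meets no side, omit the term with $\sigma_a$, here and below. The function $\mathcal F_aF$ lies in $\Dom H$ and is supported in $4D_a$, and $\mathcal F_a$ commutes with $\Delta$. For a function $u$ on $\Omega$, let $\widetilde u$ be its extension to $4D_a$ that is odd under $\sigma_a$. Then
\begin{equation}\label{eq:unfold}
\int_\Omega(\mathcal F_aF)\,\overline u=\int_{\mathbb R^2}F\,\overline{\widetilde u}.
\end{equation}
Put $\eta_a(x)=\eta((x-z_a)/s_a)$ and $\eta_a^+(x)=\eta((x-z_a)/2s_a)$.

The parameters of the algorithm are
\begin{equation}\label{eq:param}
\delta=(\varepsilon/\lambda)^{C_1},\qquad \rho=\delta^{2/\beta},\qquad K=C_2\log^2(1/\delta).
\end{equation}
We choose $C_2$ so large that the quantities $\delta^{-C}e^{-c\sqrt K}$ occurring below are at most $\delta^7$. We then choose $C_1$ so large that $K\le1/\delta$ and that the quantities $\lambda^C\sqrt\delta$ occurring below are at most $\varepsilon$. The exponents $C$ in these expressions do not depend on $C_1$ or $C_2$.

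For $1\le k\le\lambda$, the \emph{trial functions} at frequency $k$ are the corner functions $f_v$ and the wave packets
\begin{equation}\label{eq:packets}
g_{a,\xi}=\mathcal F_a\big(\eta_a^+e^{\imath\xi\cdot(x-z_a)}\big),\qquad d(z_a)\ge\rho,\quad \xi\in\frac1{2s_a}\mathbb Z^2,\quad \big||\xi|-k\big|\le\frac K{s_a}.
\end{equation}
All of them are bounded by $2$. There are $\mathcal O(\log(1/\delta))$ disks with $d(z_a)\ge\rho$, and each carries $\mathcal O(K(ks_a+K))$ packets. Thus the number of trial functions is $R=\tO(k)$, and $R\le1/\delta$ if $C_1$ is large.

Let $\Phi:\mathbb C^R\to\Dom H$ send a vector of coefficients to the corresponding combination of trial functions. Define the Hermitian matrices
\begin{equation}\label{eq:pencil}
\mathsf A=\Phi^*T,\qquad \mathsf G=T^*T+\delta^4I,\qquad\text{where } T=(H-k^2)\Phi .
\end{equation}
The term $\delta^4I$ compensates for linear dependence among the trial functions.

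\subsection{Fast algorithms}
The large positive eigenvalues of the pencil $(\mathsf A,\mathsf G)$ approximate the numbers $1/(\lambda_i^2-k^2)$. The first algorithm moves $k$ up the spectrum, and uses the frequencies already found to keep $k$ away from all of them.

\begin{algo}[Frequencies and precomputation]\label{alg:pre}
Start with $k=1$, and repeat the following steps while $k\le\lambda$.
\begin{enumerate}
\item Compute the sparse approximations $\widetilde{\mathsf A},\widetilde{\mathsf G}$ of Lemma~\ref{lem:width}.
\item Apply Lemma~\ref{lem:solver} to them with tolerance $\delta$. This gives numbers $\theta_1\ge\theta_2\ge\cdots$ and a compressed matrix $\widetilde{\mathsf X}$, whose columns we order accordingly. For $\theta_l>0$, put $\mu_l=(k^2+1/\theta_l)^{1/2}$.
\item Let $k'$ be the midpoint of a longest component of $[k+1,k+2]\setminus\{\mu_1,\mu_2,\ldots\}$.
\item Append the numbers $\mu_l<k'$ to the list $\widetilde\lambda_1,\widetilde\lambda_2,\ldots$. Store $\widetilde{\mathsf X}$ and the $\theta_l$, and replace $k$ by $k'$.
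\end{enumerate}
\end{algo}

\begin{algo}[Fast application of $\widetilde B$]\label{alg:B}
The input is $\alpha\in\mathbb C^n$.
\begin{enumerate}
\item In each window, put $y_l=\alpha_i/\theta_l$ if $\mu_l$ was listed as $\widetilde\lambda_i$ with $i\le n$, and $y_l=0$ otherwise. Compute $\widetilde{\mathsf X}y$.
\item Add these vectors over all windows. This gives a coefficient $c_{a,\xi}$ for each packet and a coefficient $c_v$ for each vertex.
\item For each $a$, evaluate $p_a=\sum_\xi c_{a,\xi}e^{\imath\xi\cdot(x-z_a)}$ at the points $x_j\in4D_a$ and at their mirror images, using the NUFFT with tolerance $\delta^4$. Return the values of $\sum_a\mathcal F_a(\eta_a^+p_a)+\sum_vc_vf_v$ at $x_1,\ldots,x_V$.
\end{enumerate}
\end{algo}

\begin{algo}[Fast application of $\widetilde B^*$]\label{alg:Bstar}
The input is $f\in\mathbb C^V$. Apply the adjoints of steps 3, 2 and 1 of Algorithm~\ref{alg:B}, in this order.
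\end{algo}

\section{Key discrete results}

We show that the trial functions capture the harmonics near frequency $k$, that the matrices \eqref{eq:pencil} have small separators, and that matrices with small separators can be diagonalized quickly.

\subsection{Accuracy of the trial space}

\begin{lemma}\label{lem:approx}
Let $\psi$ be a normalized eigenfunction with frequency $\mu$, where $\mu\ge1$ and $|\mu-k|\le4$. There is $\mathbf c\in\mathbb C^R$ with
\[
\|\mathbf c\|\le1/\delta,\qquad \|(H+1)(\psi-\Phi\mathbf c)\|\le\delta .
\]
\end{lemma}

\begin{proof}
We give $f_v$ the coefficient $b_v$ from Lemma~\ref{lem:corner}. It remains to approximate $\psi'$ by packets.

\emph{Partition of unity.} On $\Omega$, let $\Sigma=\sum_a(\eta_a+\eta_a\circ\sigma_a)$, summed over all the disks. Then $\Sigma\ge1$, and the even extension of $\Sigma$ to $4D_a$ is $(C,s_a)$-regular. Hence $\chi_a=\eta_a/\Sigma$ is $(C,s_a)$-regular and supported in $2D_a$. Put $F_a=\chi_a\widetilde{\psi'}$. Since $\mathcal F_aF_a=(\eta_a+\eta_a\circ\sigma_a)\psi'/\Sigma$, we have
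\[
\psi'=\omega\psi'+\sum_{d(z_a)\ge\rho}\mathcal F_aF_a,\qquad\text{where }\ \omega=\frac1\Sigma\sum_{d(z_a)<\rho}(\eta_a+\eta_a\circ\sigma_a).
\]
All terms except possibly $\omega\psi'$ lie in $\Dom H$, so this term does too.

\emph{The innermost part.} The function $\omega$ equals $1$ where $d\le\rho/2$ and $0$ where $d\ge2\rho$. It satisfies $|\nabla^m\omega|\le C\rho^{-m}$ for $m\le2$. On its support, $\Delta\psi'=-\mu^2\psi$. The product rule and Lemma~\ref{lem:corner} give $|(H+1)(\omega\psi')|\le\lambda^C\rho^{\beta-1}$ on a set of area $\mathcal O(\rho^2)$. Thus
\[
\|(H+1)(\omega\psi')\|\le\lambda^C\rho^\beta=\lambda^C\delta^2\le\delta/2 .
\]

\emph{The other parts.} We claim that
\begin{equation}\label{eq:Fa}
|\widehat{F_a}(\xi)|\le\lambda^Cs_a^2\exp\Big(-c\sqrt{s_a\big||\xi|-k\big|}\Big).
\end{equation}
By the reflection principle, $\widetilde\psi$ solves the Helmholtz equation on $4D_a$. So Lemma~\ref{lem:shell} gives this bound for $\chi_a\widetilde\psi$, because $s_a|\mu-k|\le4$. The function $\chi_a\widetilde{f_v}$ vanishes unless $d(z_a)\le3r_*/\lambda$. In that case it is $(C,s_a)$-regular and $ks_a\le1$, so \eqref{eq:decay} gives the bound for it as well. This proves \eqref{eq:Fa}.

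Expand $F_a$ in a Fourier series on the square of side $4\pi s_a$ centered at $z_a$, which contains $4D_a$. Since $\eta_a^+=1$ on the support of $F_a$,
\[
F_a=\sum_{\xi\in(2s_a)^{-1}\mathbb Z^2}c_{a,\xi}\,\eta_a^+e^{\imath\xi\cdot(x-z_a)},\qquad |c_{a,\xi}|=\frac{|\widehat{F_a}(\xi)|}{(4\pi s_a)^2}.
\]
Keep the terms allowed in \eqref{eq:packets}. For every $\xi$ we have $\|(H+1)g_{a,\xi}\|\le Cs_a(|\xi|+1/s_a)^2$, and $s_a\ge c\rho$. By \eqref{eq:Fa}, the discarded terms of all the disks contribute at most $\delta^{-C}e^{-c\sqrt K}\le\delta/2$.

Finally, Parseval's identity gives $\sum_\xi|c_{a,\xi}|^2\le\|F_a\|_\infty^2\le\lambda^C$. Hence $\|\mathbf c\|^2\le\lambda^C\log(1/\delta)\le\delta^{-2}$.
\end{proof}

\subsection{Width of the matrices}
A \emph{layout of width $w$} for a matrix assigns a closed real interval to each index, subject to two conditions. No point lies in more than $w$ of the intervals, and the entry $(i,j)$ vanishes whenever the intervals of $i$ and $j$ are disjoint. The next lemma is the only place where the angles of the polygon affect the cost.

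\begin{lemma}\label{lem:width}
In $\tO(kW)$ operations, one can compute Hermitian matrices $\widetilde{\mathsf A},\widetilde{\mathsf G}$ with
\[
\|\widetilde{\mathsf A}-\mathsf A\|\le\delta^5,\qquad \|\widetilde{\mathsf G}-\mathsf G\|\le\delta^5,\qquad\|\widetilde{\mathsf A}\|\le\delta^{-C},
\]
together with a common layout of width $w=\tO(W)$.
\end{lemma}

\begin{proof}
\emph{An almost conserved quantity.} For an integer $q\ge1$, let $\zeta=\max_e\dist(q\vartheta_e,\mathbb Z)$. We first show that $q$ can be chosen with
\begin{equation}\label{eq:q}
q+\lambda\zeta\le CW .
\end{equation}
If $D=0$, take a common denominator of the $\vartheta_e$, so that $\zeta=0$. Otherwise, there are an integer $N\ge1$ and reals $\alpha_1,\ldots,\alpha_D$ such that each $N\vartheta_e$ is an integer combination of $1,\alpha_1,\ldots,\alpha_D$. Put $Q=\lceil\lambda^{1/(D+1)}\rceil$. Dirichlet's approximation theorem gives $1\le q'\le Q^D$ with $\dist(q'\alpha_m,\mathbb Z)\le1/Q$ for all $m$. Then $q=Nq'$ satisfies \eqref{eq:q}. A suitable $q$ is found by searching through $\mathcal O(W)$ candidates.

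For $\xi\ne0$, define
\[
t(\xi)=\dist(q\arg\xi,\,2\pi\mathbb Z)\in[0,\pi].
\]
The linear part $\sigma'$ of the reflection in a side $e$ sends $\arg\xi$ to $2\pi\vartheta_e-\arg\xi$. Therefore
\begin{equation}\label{eq:conserved}
|t(\sigma'\xi)-t(\xi)|\le2\pi\zeta .
\end{equation}

\emph{The intervals.} Assign $[0,\pi]$ to each corner function and to each packet with $ks_a\le4K$. There are $\mathcal O(K^2\log(1/\delta))$ such indices. To each remaining packet $g_{a,\xi}$, assign
\[
[\,t(\xi)-\ell_a,\ t(\xi)+\ell_a\,],\qquad \ell_a=\frac{4qK}{ks_a}+2\pi\zeta .
\]

Fix a point $t$ and a disk $D_a$ with $ks_a>4K$. The vectors $\xi$ whose interval contains $t$ lie in $2q$ sectors, each of angle $2\ell_a/q$. Rescale the lattice of frequencies to $\mathbb Z^2$. Each sector then meets the annulus in \eqref{eq:packets} in a region of thickness $4K$ and length $\mathcal O(K+\zeta ks_a/q)$. So the number of these $\xi$ is
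\[
\mathcal O(qK^2+K\zeta ks_a)=\mathcal O(K^2W).
\]
Summing over the disks, no point lies in more than $w=\mathcal O(K^2W\log(1/\delta))$ intervals.

\emph{The entries.} The entries of $\Phi^*T$ and $T^*T$ between $g_{a,\xi}$ and $g_{b,\xi'}$ vanish unless $4D_a$ meets $4D_b$. In that case, \eqref{eq:unfold} writes each entry as a sum of at most two integrals
\begin{equation}\label{eq:entry}
\int\Gamma(x)e^{\imath(\xi-\xi'')\cdot x}\,\dd x,\qquad \xi''\in\{\xi',\sigma'\xi'\}.
\end{equation}
Here $\sigma'$ belongs to the nearby side, if there is one. The amplitude $\Gamma$ is explicit, supported in $4D_a$, and $(\delta^{-C},s_a)$-regular. An entry between $g_{a,\xi}$ and $f_v$ has the same form, with $\xi''=0$.

If $s_a|\xi-\xi''|>K$, we replace \eqref{eq:entry} by zero. Otherwise we use the trapezoidal rule with spacing $\pi s_a/K$, which has $\mathcal O(K^2)$ nodes in $4D_a$. By \eqref{eq:decay} and Poisson summation, the error in both cases is at most $\delta^{-C}e^{-c\sqrt K}\le\delta^7$.

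Different corner functions have disjoint supports. The diagonal entries for $f_v$ reduce to the radial integrals for $\langle Hf_v,f_v\rangle$, $\|Hf_v\|^2$ and $\|f_v\|^2$. The first two integrands vanish near $r=0$, and so does the third after one integration by parts. The one-dimensional trapezoidal rule computes them to the same accuracy.

\emph{Sparsity.} Suppose that $ks_a>4K$, and that the integral \eqref{eq:entry} for two packets is not replaced by zero. Then $|\xi|\ge3k/4$ and $|\xi-\xi''|\le K/s_a$. So the angle between $\xi$ and $\xi''$ is at most $4K/(ks_a)$. By \eqref{eq:conserved}, $|t(\xi)-t(\xi')|\le\ell_a$, and the two intervals meet. The interval $[0,\pi]$ meets all the others. Thus our intervals form a layout.

We compute the entries on and above the diagonal, take real parts on the diagonal, and complete the matrices by Hermitian symmetry. At most $Rw$ pairs of intervals meet, and these pairs are found by sorting. The cost is therefore $\tO(Rw)=\tO(kW)$. Each entry has size at most $\delta^{-C}$ and error at most $\delta^6$. Since $R\le1/\delta$, the norm bounds follow.
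\end{proof}

\subsection{Diagonalization at small width}
The next lemma is a version of the divide-and-conquer methods in \cite{Geo,GE,VXCB}. We include a proof because we need it for pencils, and with worst-case error bounds.

\begin{lemma}\label{lem:solver}
Let $\mathsf A,\mathsf G$ be Hermitian $R\times R$ matrices with a given common layout of width $w$. Suppose that $\|\mathsf A\|\le M$ and $\mathsf G\succeq M^{-1}I$, where $M\ge2$, and let $0<\delta<1/2$. In $Rw^2\polylog(RM/\delta)$ operations, one can compute a real diagonal matrix $\Theta$ and a representation of a matrix $\widetilde{\mathsf X}$ with these properties.
\begin{enumerate}
\item[(i)] There is a matrix $\mathsf X$ with
\[
\mathsf X^*\mathsf G\mathsf X=I,\qquad \|\mathsf X^*\mathsf A\mathsf X-\Theta\|\le\delta,\qquad \|\mathsf X-\widetilde{\mathsf X}\|\le\delta .
\]
\item[(ii)] Both $\widetilde{\mathsf X}$ and $\widetilde{\mathsf X}^*$ can be applied in $Rw\polylog(RM/\delta)$ operations.
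\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A tree.} Let $t$ be a median of the midpoints of the intervals. Arrange the at most $w$ indices whose intervals contain $t$ in a chain. Below this chain, attach the trees built recursively from the intervals to the left of $t$ and from those to the right. Each of these two families has at most $R/2$ members, so the tree has $h\le w(1+\log_2R)$ levels.

Call two indices \emph{comparable} if one is an ancestor of the other. Nonzero entries occur only between comparable indices. If $\mathcal T_j$ is the subtree rooted at $j$, then $\sum_j|\mathcal T_j|\le Rh$.

\emph{Removing $\mathsf G$.} Perform Cholesky elimination on $\mathsf G$, taking descendants before ancestors, and apply the same row and column operations to $\mathsf A$. The pivot $i$ adds a multiple of column $i$ to column $j$ for each ancestor $j$ of $i$, and does the same with rows. An index comparable with $i$ is comparable with $j$, so the sparsity pattern is preserved. Column $i$ has at most $h+|\mathcal T_i|$ nonzero entries, so the total cost is $\mathcal O(Rh^2)$.

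After a diagonal scaling, we have a product $\mathsf S$ of $\mathcal O(Rh)$ elementary matrices with $\mathsf S^*\mathsf G\mathsf S=I$. The matrix $\mathsf C=\mathsf S^*\mathsf A\mathsf S$ has the same pattern. Moreover $\|\mathsf S\|^2\le M$ and $\|\mathsf C\|\le M^2$.

\emph{Diagonalizing $\mathsf C$.} Put $\delta_0=\delta/(4h^2M^2)$. Working upward from the leaves, we construct a unitary matrix $\mathsf Q_j$ that approximately diagonalizes the block $\mathsf C_j$ of $\mathsf C$ indexed by $\mathcal T_j$.

Let $\mathsf Q'$ be the direct sum of the matrices of the children of $j$ and a $1\times1$ identity. Different children are not coupled by $\mathsf C$. Hence, up to the largest error already made for a child, $\mathsf Q'^*\mathsf C_j\mathsf Q'$ is an arrowhead matrix: it is diagonal except for its last row and column. We compute the last column by one fast application of $\mathsf Q'^*$. We divide this arrowhead matrix by $2M^2$ and apply Lemma~\ref{lem:arrow} with tolerance $\delta_0$, obtaining a unitary matrix $\mathsf U_j$. Set $\mathsf Q_j=\mathsf Q'\mathsf U_j$.

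By induction, $\mathsf Q_j$ is a product of at most $h$ block diagonal unitary matrices, whose blocks are the $\mathsf U_i$ and identities. Replacing each $\mathsf U_i$ by its fast approximation changes the product by at most $2h\delta_0$. So $\mathsf Q_j$ and its adjoint can be applied, with this error, in $|\mathcal T_j|h\polylog(RM/\delta)$ operations.

Each level adds at most $2h\delta_0M^2+2\delta_0M^2$ to the diagonalization error. The total is at most $\delta$, which also shows that every arrowhead matrix above has norm at most $2M^2$. Summing the costs over $j$ gives $Rh^2\polylog(RM/\delta)$. Finally, let $\mathsf X=\mathsf S\mathsf Q_{\rm root}$, and define $\widetilde{\mathsf X}$ by using the approximate factors.
\end{proof}

\section{Conclusion}
Separation of variables is not needed for a nearly linear eigenfunction transform. In a rational polygon, the conservation of direction is enough, even though every diffracting corner breaks it. The same structure gives the spectrum itself at polylogarithmic cost per eigenvalue.

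Our results are operation counts in exact arithmetic. The powers of the logarithm are large and have not been optimized, the constants depend on the polygon, and we have not carried out numerical experiments. We do not obtain nearly linear bounds for irrational polygons or for general polyhedra. Domains bounded by arcs of confocal conics are a natural next case, since their billiards also have a conserved quantity.

\appendix

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:surface}}\label{app:proof}

Claim~\ref{cl:window} treats a single window. Claims~\ref{cl:acc} and~\ref{cl:cost} then give the accuracy and the cost asserted in Theorem~\ref{thm:main}.

By \eqref{eq:weyl}, there is $C_0\ge1$ such that at most $C_0\lambda^2$ frequencies are at most $\lambda+4$. We call $k$ \emph{admissible} if
\[
|k-\lambda_j|\ge(8C_0\lambda^2)^{-1}\qquad\text{for all }j .
\]

\subsection{Accuracy in one window}
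Lemma~\ref{lem:width} gives $\widetilde{\mathsf G}\succeq\frac12\delta^4I$. So step 2 of Algorithm~\ref{alg:pre} can apply Lemma~\ref{lem:solver} with $M=\delta^{-C}$. Let $\mathsf X$ and $\Theta=\operatorname{diag}(\theta_l)$ be as in that lemma, and note that $\|\mathsf X\|^2\le2\delta^{-4}$. Let $e_l$ be the $l$-th coordinate vector.

\begin{claim}\label{cl:window}
Let $k\in[1,\lambda]$ be admissible, and let $j_0$ be the number of frequencies below $k$.
\begin{enumerate}
\item[(i)] If $\lambda_{j_0+l}\le k+3$ or $\mu_l\le k+3$, then $\mu_l$ is defined and $|\mu_l-\lambda_{j_0+l}|\le\lambda^C\delta$.
\item[(ii)] Let $k'\in(k,k+2]$ also be admissible. The span of the $\psi_j$ with $k<\lambda_j<k'$ has an orthonormal basis $(\phi_{j_0+l})_l$ such that $\phi_{j_0+l}$ involves only frequencies within $\varepsilon$ of $\lambda_{j_0+l}$, and
\[
\big\|\theta_l^{-1}\Phi\mathsf Xe_l-\phi_{j_0+l}\big\|_\infty\le\lambda^C\sqrt\delta .
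\]
\end{enumerate}
\end{claim}

\begin{proof}
\emph{The pencil is a compression of the resolvent.} On $L^2(\Omega)\oplus\mathbb C^R$, define
\[
\mathcal R=(H-k^2)^{-1}\oplus0,\qquad Y\mathbf c=(T\mathbf c,\ \delta^2\mathbf c).
\]
Then $\|\mathcal R\|\le\lambda^C$, $\mathsf G=Y^*Y$ and $\mathsf A=Y^*\mathcal RY$. By Lemmas~\ref{lem:width} and~\ref{lem:solver}, the map $Z=Y\mathsf X$ satisfies
\begin{equation}\label{eq:Z}
\|Z^*Z-I\|\le2\delta,\qquad \|Z^*\mathcal RZ-\Theta\|\le3\delta .
\end{equation}
Its range $\mathcal Y$ is the range of $Y$.

Let $\mathcal E$ be the span of the vectors $(\psi_j,0)$ with $k<\lambda_j\le k+4$. For such a $j$, take $\mathbf c$ from Lemma~\ref{lem:approx}. Then
\[
\big\|Y\mathbf c-(\lambda_j^2-k^2)(\psi_j,0)\big\|\le(\lambda^2+1)\delta .
\]
Since $k$ is admissible and $\dim\mathcal E\le C_0\lambda^2$, the orthogonal projections onto these spaces satisfy
\begin{equation}\label{eq:angle}
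\|(I-P_{\mathcal Y})P_{\mathcal E}\|\le\lambda^C\delta .
\end{equation}

\emph{Rotating the trial space.} There is an orthogonal decomposition $\mathcal Y=P_{\mathcal Y}\mathcal E\oplus\mathcal Y_2$, where $\mathcal Y_2=\mathcal Y\cap\mathcal E^\perp$. Let $U$ be the identity on $\mathcal Y_2$. On $P_{\mathcal Y}\mathcal E$, let $U$ be the unitary polar factor of the projection onto $\mathcal E$. By \eqref{eq:angle}, $U$ is an isometry from $\mathcal Y$ onto $\mathcal E\oplus\mathcal Y_2$ that differs from the inclusion by at most $\lambda^C\delta$.

Put
\[
Z'=UZ(Z^*Z)^{-1/2},\qquad \mathsf M=Z'^*\mathcal RZ'.
\]
Then $Z'$ is an isometry onto $\mathcal E\oplus\mathcal Y_2$, and \eqref{eq:Z} gives
\begin{equation}\label{eq:M}
\|Z'-Z\|\le\lambda^C\delta,\qquad\|\mathsf M-\Theta\|\le\lambda^C\delta .
\end{equation}

The space $\mathcal E$ is invariant under $\mathcal R$. On $\mathcal E^\perp$ we have $\mathcal R\preceq t_0I$, where $t_0=((k+4)^2-k^2)^{-1}$. Hence the largest $\dim\mathcal E$ eigenvalues of $\mathsf M$ are exactly the numbers $1/(\lambda_{j_0+l}^2-k^2)$, with eigenvectors $Z'^*(\psi_{j_0+l},0)$. All the other eigenvalues are at most $t_0$. In particular, $\mathsf M$ has no spurious eigenvalue above $t_0$.

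By \eqref{eq:M} and Weyl's inequality, $\theta_l$ is within $\lambda^C\delta$ of the $l$-th largest eigenvalue of $\mathsf M$. Either hypothesis in (i) therefore forces $l\le\dim\mathcal E$. The map $\mu\mapsto1/(\mu^2-k^2)$ and its inverse have Lipschitz constants at most $\lambda^C$ in the relevant range. This proves (i).

\emph{Eigenfunctions.} Divide the frequencies in $(k,k')$ into clusters, by cutting at every gap longer than $\sqrt\delta$. Each cluster has diameter at most $C_0\lambda^2\sqrt\delta\le\varepsilon$. Since $k'$ is admissible, the eigenvalues of $\mathsf M$ that belong to a cluster are at distance at least $\lambda^{-C}\sqrt\delta$ from all its other eigenvalues.

Let $\lambda_{j_0+l}$ lie in a given cluster. By \eqref{eq:M}, $\|(\mathsf M-\theta_l)e_l\|\le\lambda^C\delta$. So $e_l$ is within $\lambda^C\sqrt\delta$ of the spectral subspace of $\mathsf M$ for that cluster. The number of these indices $l$ equals the dimension of the subspace, which is at most $C_0\lambda^2$. Projecting the $e_l$ onto the subspace and taking the polar factor gives an orthonormal basis $(e_l')$ of it with $\|e_l'-e_l\|\le\lambda^C\sqrt\delta$.

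Define $\phi_{j_0+l}$ by $Z'e_l'=(\phi_{j_0+l},0)$. These functions are orthonormal, and each is a combination of the eigenfunctions in its own cluster. Write $\phi=\phi_{j_0+l}$. The first component of $Ze_l-Z'e'_l$ gives
\[
\|(H-k^2)\Phi\mathsf Xe_l-\phi\|\le\lambda^C\sqrt\delta .
\]
The bound on the diameter of the cluster gives $\|(H-k^2)\theta_l\phi-\phi\|\le\lambda^C\sqrt\delta$. Subtract, and use $\theta_l^{-1}\le\lambda^C$ and $\|(H+1)(H-k^2)^{-1}\|\le\lambda^C$. We obtain
\[
\|(H+1)(\theta_l^{-1}\Phi\mathsf Xe_l-\phi)\|\le\lambda^C\sqrt\delta .
\]
Now (ii) follows from \eqref{eq:sup}.
\end{proof}

\subsection{Accuracy of the algorithms}

\begin{claim}\label{cl:acc}
The error bounds in Theorem~\ref{thm:main} hold.
\end{claim}

\begin{proof}
Since $\Omega\subset[-1,1]^2$, we have $\lambda_1\ge\pi/\sqrt2>2$. So $k=1$ is admissible, and no frequency lies below it.

Suppose that $k\le\lambda$ is admissible. By Claim~\ref{cl:window}(i), at most $C_0\lambda^2$ of the $\mu_l$ lie in $[k+1,k+2]$. Hence $k'$ is at distance at least $(4C_0\lambda^2)^{-1}$ from all the $\mu_l$ and from the ends of this interval. Every frequency in the interval is within $\lambda^C\delta$ of some $\mu_l$, so $k'$ is admissible. Moreover, $\mu_l<k'$ exactly when $\lambda_{j_0+l}<k'$.

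By induction, Algorithm~\ref{alg:pre} lists every frequency up to $\lambda$, with its multiplicity and with error at most $\varepsilon$. The bases from Claim~\ref{cl:window}(ii) for different windows are mutually orthogonal. The first $n$ of these functions form an $\varepsilon$-resolved eigenbasis, which does not depend on the points $x_j$.

Algorithm~\ref{alg:B} is linear, so it applies a matrix $\widetilde B$. Consider its column $i=j_0+l$. Replacing $\mathsf X$ by $\widetilde{\mathsf X}$ changes the function $\theta_l^{-1}\Phi\mathsf Xe_l$ by at most $2\theta_l^{-1}\sqrt R\,\delta\le\lambda^C\sqrt\delta$ at each point. The vector $\theta_l^{-1}\widetilde{\mathsf X}e_l$ has $\ell^1$ norm at most $\lambda^C\delta^{-3}$, so the NUFFT adds an error of at most $\lambda^C\delta$. Therefore
\[
|\widetilde B_{ji}-\phi_i(x_j)|\le\lambda^C\sqrt\delta\le\varepsilon\qquad\text{for all }i,j.
\]
This entrywise bound is equivalent to each of the two bounds in Theorem~\ref{thm:main}(b).
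\end{proof}

\subsection{Computational complexity}

\begin{claim}\label{cl:cost}
The operation counts in Theorem~\ref{thm:main} hold.
\end{claim}

\begin{proof}
There are at most $\lambda$ windows. In each of them, $R=\tO(\lambda)$ and $w=\tO(W)$. By Lemmas~\ref{lem:width} and~\ref{lem:solver}, Algorithm~\ref{alg:pre} takes $\tO(\lambda^2W^2)=\tO(nW^2)$ operations. Steps 1 and 2 of Algorithm~\ref{alg:B} take $\tO(\lambda^2W)=\tO(nW)$ operations.

In step 3, the frequencies of $p_a$ lie in a square with $\mathcal O((\lambda s_a+K)^2)=\tO(n)$ lattice points. There are $\tO(1)$ disks, so all the NUFFTs together take $\tO(n+V)$ operations. The corner functions do not depend on the window, and evaluating them takes $\mathcal O(V)$ operations. The adjoint of each step has the same cost.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\subsection{Rational surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
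A point of $X$ is specified by a triangle and its coordinates in that triangle. The proof above used the geometry of $\Omega$ in four ways, which we treat in turn.

\emph{Spectral bounds.} Rescale $X$ so that its least positive frequency exceeds $2$. If $0$ is an eigenvalue, then its eigenfunction is constant, and we add it to the output directly. It lies below every window, so Claim~\ref{cl:window} is unaffected. The bounds \eqref{eq:weyl} follow from Dirichlet--Neumann bracketing over the triangles.

The inequality $\|u\|_{L^6}\le C\|u\|_{H^1}$ holds on each triangle, and hence on $X$. By \cite[Thm.~2.4.2]{Dav}, it implies $\|e^{-t(H+1)}\|_{L^2\to L^\infty}\le Ct^{-3/4}$. For large $t$, the semigroup property gives exponential decay. Integrating in $t$ proves \eqref{eq:sup}.

\emph{Disks.} Let $d$ be the geodesic distance to the vertices of the triangulation. For small $c_0$, we have $s_a\le1$, and the disk of radius $c_0d(z)$ about $z$ meets at most one side of the triangulation. Give this disk the coordinates of a triangle containing $z$.

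Across an interior side, continue these coordinates by the gluing isometry. At a boundary side, define $\mathcal F_a$ and $\widetilde u$ by odd reflection in the Dirichlet case and by even reflection in the Neumann case. Then \eqref{eq:unfold}, the reflection principle and the partition of unity in Lemma~\ref{lem:approx} hold as before.

\emph{Corners.} The link of a vertex is a circle, or an arc with a boundary condition at each end. The eigenfunctions of $-\partial_\theta^2$ on the link are trigonometric. Their eigenvalues are $\nu_m^2$, where the exponents $\nu_m\ge0$ grow linearly in $m$.

For each $m$ with $\nu_m\le1$, include the corner function \eqref{eq:corner} with exponent $\nu_m$ and the corresponding angular factor. These finitely many functions are harmonic near the vertex and lie in $\Dom H$. The proof of Lemma~\ref{lem:corner} applies with $\beta=\min(1,\nu'-1)$, where $\nu'$ is the least exponent above $1$ at any vertex. Two different corner functions at the same vertex have orthogonal angular factors, so the matrix entries between them vanish.

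\emph{Directions.} In \eqref{eq:entry}, $\xi''$ is now the image of $\xi'$ under an element of the finite group in the definition of a rational surface. After a rotation of the plane, this group is contained in a dihedral group $\{\theta\mapsto\pm\theta+2\pi m/q:m\in\mathbb Z\}$. That group preserves $t(\xi)$. So Lemma~\ref{lem:width} holds with this fixed $q$, with $\zeta=0$ and with $W=1$.

Lemma~\ref{lem:solver} and Claims~\ref{cl:window}--\ref{cl:cost} use only these facts.
\end{proof}

\subsection{Auxiliary lemma}
The following lemma is essentially from \cite{GE}; see also \cite{Sob}.

\begin{lemma}\label{lem:arrow}
Let $\mathsf H$ be a Hermitian $m\times m$ arrowhead matrix with $\|\mathsf H\|\le1$, and let $0<\delta_0<1/2$. In $m\polylog(m/\delta_0)$ operations, one can compute a real diagonal matrix $\Theta$ and a representation of a matrix $\widetilde{\mathsf U}$ such that some unitary matrix $\mathsf U$ satisfies
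\[
\|\mathsf U^*\mathsf H\mathsf U-\Theta\|\le\delta_0,\qquad\|\mathsf U-\widetilde{\mathsf U}\|\le\delta_0 .
\]
Both $\widetilde{\mathsf U}$ and $\widetilde{\mathsf U}^*$ can be applied in $m\polylog(m/\delta_0)$ operations.
\end{lemma}

\begin{proof}
Let the diagonal be $d_1,\ldots,d_{m-1},a$, and let the last column be $z_1,\ldots,z_{m-1},a$. After a permutation and a diagonal unitary change of basis, the $d_i$ are nondecreasing and $z_i\ge0$.

Put $\gamma=\delta_0/(4m)$. Replace $d_i$ by $d_i+i\gamma$ and $z_i$ by $z_i+\gamma$. This changes the matrix by at most $\delta_0/2$, and ensures that $d_{i+1}-d_i\ge\gamma$ and $z_i\ge\gamma$. Let $\mathsf U$ be the eigenvector matrix of the perturbed matrix. Its eigenvalues $t_j\in[-2,2]$ are the roots of
\[
F(t)=t-a+\sum_i\frac{z_i^2}{d_i-t}.
\]
There is one root in each interval cut out by the poles, and $F'\ge1$. The columns of $\mathsf U$ are
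\begin{equation}\label{eq:cauchy}
F'(t_j)^{-1/2}\Big(\frac{z_1}{t_j-d_1},\ldots,\frac{z_{m-1}}{t_j-d_{m-1}},1\Big)^{\!\top}.
\end{equation}

If $|t_j-d_i|\le\gamma/2$, then $F(t_j)=0$ gives $z_i^2/|t_j-d_i|\le4+8/\gamma$. Hence $|t_j-d_i|\ge\gamma^3/12$ for all $i,j$.

We find all the roots by simultaneous bisection, staying at distance at least $\gamma^3/12$ from the poles. Each round evaluates $F$ at $m$ points by the fast summation of \S\ref{app:fast}, with error at most $\delta_1$. If a computed value has modulus at most $\delta_1$, then that point is within $2\delta_1$ of the root, because $F'\ge1$. Otherwise the computed sign is correct. So $\mathcal O(\log(1/\delta_1))$ rounds give all the roots to within $2\delta_1$.

One more fast summation gives the numbers $F'(t_j)$. The entries of \eqref{eq:cauchy} are Lipschitz in $t_j$, with constants polynomial in $1/\gamma$. Apart from its last row, $\mathsf U$ is a Cauchy matrix multiplied by two diagonal matrices, so fast summation applies it and its adjoint. It suffices to take $\delta_1$ and the summation tolerances to be a large fixed power of $\gamma$.
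\end{proof}

\section{Conventions}\label{app:conv}

\subsection{Regular functions}\label{app:gevrey}
We write $\widehat F(\xi)=\int F(x)e^{-\imath\xi\cdot x}\,\dd x$. A function $F$ is \emph{$(A,s)$-regular} if, for all multi-indices $\alpha$,
\[
|\partial^\alpha F|\le A\,(C/s)^{|\alpha|}(|\alpha|!)^2 .
\]
These are the Gevrey bounds of order $2$ at scale $s$; see \cite[Ch.~1]{Rod}. They have the following properties, in which the constant $C$ may increase.
\begin{itemize}
\item The product of an $(A,s)$-regular and an $(A',s)$-regular function is $(AA',s)$-regular.
\item A first derivative of an $(A,s)$-regular function is $(CA/s,s)$-regular.
\item If $F\ge1$ is $(C,s)$-regular, then so is $1/F$.
\item The analytic function $r^\nu\sin\nu\theta$ is $(Cs^\nu,s)$-regular on a disk of radius $4s$ whose distance from the origin is comparable to $s$.
\end{itemize}
If $F$ is $(A,s)$-regular and supported in a ball of radius $Cs$ in $\mathbb R^m$, where $m=1$ or $2$, then repeated integration by parts gives
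\begin{equation}\label{eq:decay}
|\widehat F(\xi)|\le CAs^m e^{-c\sqrt{s|\xi|}} .
\end{equation}

Let $b(t)=e^{-1/t}$ for $t>0$ and $b(t)=0$ otherwise. Our cutoff is the $(C,1)$-regular function
\[
\eta(x)=\frac{b(4-|x|^2)}{b(4-|x|^2)+b(|x|^2-1)} .
\]

\subsection{Bessel functions}
For $\nu\ge0$, put $\mathcal J_\nu(t)=\Gamma(\nu+1)(2/t)^\nu J_\nu(t)$. The power series of $J_\nu$ gives
\begin{equation}\label{eq:bessel}
1-t^2/4\le\mathcal J_\nu(t)\le1,\qquad|\mathcal J_\nu'(t)|\le t\qquad(0\le t\le1).
\end{equation}

\subsection{Spectral bounds}
Comparison with a square containing $\Omega$ and a square contained in $\Omega$ gives
\begin{equation}\label{eq:weyl}
\#\{j:\lambda_j\le t\}\le Ct^2\quad(t\ge1),\qquad\lambda_n\le C\sqrt n .
\end{equation}
By the maximum principle, the Green function of $\Omega$ lies between $0$ and $\frac1{2\pi}\log(3/|x-y|)$. Hence
\begin{equation}\label{eq:sup}
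\|u\|_\infty\le C\|(H+1)u\|\qquad(u\in\Dom H).
\end{equation}

\subsection{Fast summation}\label{app:fast}
We use two standard algorithms. Each applies a fixed matrix whose entries are within a prescribed tolerance $\tau$ of the true ones, and each can apply the adjoint of this matrix at the same cost.
\begin{itemize}
\item The NUFFT \cite{DR,Bar} evaluates a trigonometric polynomial with $m\times m$ frequencies at $V$ arbitrary points in $(m^2+V)\polylog(m/\tau)$ operations.
\item Let $x_i,y_j\in[-2,2]$, for $1\le i,j\le m$, satisfy $|x_i-y_j|\ge\gamma$, and let $p\in\{1,2\}$. The one-dimensional fast multipole method applies the matrix $((x_i-y_j)^{-p})_{i,j}$ in $m\polylog(m/(\gamma\tau))$ operations; see \cite{DGR,Sob}.
\end{itemize}

\end{document}
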